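\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ldim}{\underline{\dim}}

\title{Sharp Bounds for Radial Projections from Affine Subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the sharp exceptional set estimate for radial projections of $\R^n$ whose centres are affine subspaces of any dimension. When the centres are points, it reduces to the planar theorem of Cs\"ornyei and Stull and its recent extension to $\R^n$. We also prove the sharp exceptional set estimate for orthogonal projections onto $k$-planes for all $n$ and $k$, which was conjectured by Cholak, Cs\"ornyei, Lutz, Lutz, Mayordomo and Stull.
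\end{abstract}

\maketitle

\section{Introduction}

Fix $1\le k\le n-1$ and put $q=n-k$. Let $\A$ be the manifold of affine $(q-1)$-planes in $\R^n$, which has dimension $q(k+1)$. Write $p_V$ for the orthogonal projection onto a subspace $V$. The radial projection with centre $L=x+V\in\A$ is the map from $\R^n\setminus L$ to the $k$-dimensional projective space of $V^\perp$ given by
\[
\pi_L y=\R\, p_{V^\perp}(y-x).
\]
We abbreviate $\pi_L(Y\setminus L)$ to $\pi_LY$. The problem studied here is to bound the dimension of the set of centres $L$ for which $\dim_H(\pi_LY)$ is small.

The case $k=n-1$, in which the centres are points, is now well understood. Following work of Orponen, Shmerkin and Wang \cite{OSW} and the solution of the Furstenberg set problem by Ren and Wang \cite{RW}, Cs\"ornyei and Stull \cite{CS} proved the following.

\begin{theorem}\label{thm:CS}
Let $X,Y\subseteq\R^2$ be Borel sets, where $\dim_H X>0$ and $X$ lies in no line. Then
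\[
\sup_{x\in X}\dim_H(\pi_xY)\ge\min\{(\dim_HX+\dim_HY)/2,\ \dim_HY,\ 1\}.
\]
\end{theorem}

They also proved this for $X$ contained in a line $\ell$, with $Y\setminus\ell$ in place of $Y$. In higher dimensions, the estimates of \cite{Ren,BFR} were recently improved to a sharp one by Liang \cite{Liang} and in \cite{HD}. One form of that result is the following.

\begin{theorem}\label{thm:points}
Let $1\le l\le n-1$ and let $X,Y\subseteq\R^n$ be Borel sets, where $\dim_HX>l-1$ and $X$ lies in no $l$-plane. Then
\[
\sup_{x\in X}\dim_H(\pi_xY)\ge\min\{(\dim_HX+\dim_HY)/2,\ \dim_HY,\ l\}.
\]
\end{theorem}

We obtain the sharp estimate for centres of every dimension. A probability measure is \emph{$a$-Frostman} if it gives mass $O(r^a)$ to every ball of radius $r$. A Borel set $Y$ carries such a measure for every $0<a<\dim_HY$. For a threshold $u$ in the non-trivial range
\begin{equation}\label{range}
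\max\{0,a-q\}<u\le\min\{a,k\},
\end{equation}
we set
\[
l=\lceil u\rceil,\qquad m=\lfloor a-u\rfloor+1,\qquad \sigma=\max\{0,\,2u-a+m-l\}.
\]

\begin{theorem}\label{thm:main}
Let $Y\subseteq\R^n$ be a Borel set carrying an $a$-Frostman measure $\nu$, and let $W$ be an affine subspace which is minimal subject to $\nu(W)>0$. If $u$ satisfies \eqref{range}, then
\begin{multline}\label{main}
\dim_H\{L\in\A:\ \dim_H(\pi_LY)<u\le\dim_H(\pi_LW)\}\\
\le q(k+1)-m(k-l+2)+\sigma .
\end{multline}
The bound is sharp for all $n,k,a,u$, even among sets with $W=\R^n$.
\end{theorem}

The condition on $\pi_LW$ discards only those centres which collapse the whole of $W$ for reasons of linear algebra. It is vacuous if $\nu$ vanishes on hyperplanes. In that case the result can be written in the form of Theorem \ref{thm:CS}. Let $1\le l\le k$, $1\le m\le q$ and $s,t>0$, and suppose that $X\subseteq\A$ is Borel,
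\[
\dim_HX\ge(q-m)(k+1)+m(l-1)+s\quad\text{and}\quad a\ge m+l-2+t.
\]
Then
\[
\sup_{L\in X}\dim_H(\pi_LY)\ge l-1+\min\{(s+t)/2,\ t,\ 1\}.
\]

\begin{remark}
Theorem \ref{thm:main} contains Theorems \ref{thm:CS} and \ref{thm:points}. If $k=n-1$, then $q=m=1$ and the right side of \eqref{main} is $\max\{l-1,2u-a\}$. Since $\dim W\ge l$, the condition $u\le\dim_H(\pi_xW)$ fails only if $\dim W=l$ and $x\in W$. But if $\dim W=l$, then every $x\notin W$ has $\dim_H(\pi_xY)\ge a$. So if $X$ lies in no $l$-plane and $\dim_HX>\max\{l-1,2u-a\}$, then $\dim_H(\pi_xY)\ge u$ for some $x\in X$. Now let $a\uparrow\dim_HY$. If $X\subseteq\ell\subset\R^2$, the same argument applies to $Y\setminus\ell$, because then $W\ne\ell$.
\end{remark}

The method also settles the corresponding problem for orthogonal projections.

\begin{theorem}\label{thm:ort}
Let $Y\subseteq\R^n$ be analytic with $\dim_HY=a$, and let $u$ satisfy \eqref{range}. Then
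\begin{equation}\label{ort}
\dim_H\{V\in G(n,k):\ \dim_H(p_VY)<u\}\le qk-m(k-l+1)+\sigma.
\end{equation}
\end{theorem}

This was conjectured by Cholak, Cs\"ornyei, Lutz, Lutz, Mayordomo and Stull \cite{CCLLMS}. They showed that the right side cannot be lowered, and they deduced the cases $k=1$ and $k=n-1$ from \cite{RW}. Earlier bounds are due to Kaufman \cite{Kau}, Mattila \cite{Mat}, Falconer \cite{Fal} and Gan \cite{GanBL}, the last of which are sharp in certain ranges. Further bounds can be obtained by iterating estimates for projections onto hyperplanes; see the discussion in \cite{DOP}. Over prime fields, Gan \cite{GanFp} showed that the planar estimate would imply the estimate in all dimensions.

\begin{remark}
Applying Theorem \ref{thm:ort} to the cone over $Y$ in $\R^{n+1}$ gives \eqref{main} with a right side that is larger by $m$. For $n=2$ this is the difference between the trivial bound and Theorem \ref{thm:CS}.
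\end{remark}

The difficulty in passing from points to subspaces is that a typical slice of a subset of a Grassmannian need not be a Frostman set, since the fine scales of one part of a subspace may determine the coarse scales of another. Our main new ingredient, Theorem \ref{thm:block}, is a lower bound for the complexity of a generic block of a matrix. It is proved by slicing at a single, extremally chosen precision. The case of a single column is an information-theoretic counterpart of the theorems of Zahl \cite{Zahl} and Gan \cite{GanU} on unions of lines and planes.

The remaining ideas are adapted from earlier work. The translation of incidence estimates into complexity inequalities follows \cite{CS,CS2}, and the bootstrapping follows \cite{OSW,CS}. The removal of heavy plates in Lemma \ref{lem:broad} goes back to Orponen \cite{Orp} and Shmerkin \cite{Shm}.

\section{Preliminaries}

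Throughout, logarithms have base $2$, and
\[
\Psi(s,t)=\min\{(s+t)/2,\ t,\ 1\}.
\]

\subsection{Discretized incidences}

Partition the lines meeting $[0,1]^e$ into dyadic cells of size $\delta$ in the standard charts, and call these cells $\delta$-tubes. Other conventions change only constants. A non-empty family of $\delta$-cubes or $\delta$-tubes is a \emph{$(\delta,s,C)$-set} if every ball of radius $r\ge\delta$ contains at most a proportion $Cr^s$ of it.

An \emph{$(s,t,\eta)$-configuration} consists of a $(\delta,t,\delta^{-\eta})$-set of $\delta$-cubes in $[0,1]^e$ and, for each of its cubes $Q$, a $(\delta,s,\delta^{-\eta})$-set $\T(Q)$ of $R$ tubes meeting $Q$. Here $R$ does not depend on $Q$. The configuration is \emph{$(d,\kappa)$-broad} if, for every $Q$, every $d$-dimensional linear subspace $\Pi$ and every $r\ge\delta$, at most $\delta^{-\eta}r^\kappa R$ tubes of $\T(Q)$ make an angle $\le r$ with $\Pi$. Put $\T=\bigcup_Q\T(Q)$.

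\begin{theorem}\label{thm:inc}
In each of the following cases, for every $\eps>0$ there is $\eta>0$ such that, for all small $\delta$, every $(s,t,\eta)$-configuration satisfies $|\T|\ge R\,\delta^{-\gamma+\eps}$.
\begin{enumerate}
\item[(a)] $e=2$, $s\in(0,1]$, $t\in(0,2]$, and $\gamma=\Psi(s,t)$.
\item[(b)] $0\le s\le t\le e-1$, and $\gamma=s$.
\item[(c)] $d$ is an integer, $0\le s=d-1<t\le d\le e-1$, the configuration is $(d,\kappa)$-broad with $\kappa>0$, and $\gamma=d-1+\eps_0$ for a certain $\eps_0=\eps_0(e,d,t,\kappa)\in(0,1]$.
\end{enumerate}
\end{theorem}

Part (a) is \cite[Theorem 4.1]{RW}. Part (b) follows from $R\gtrsim\delta^{\eta-s}$ and the elementary estimate \cite[Corollary 2.10]{Ren}
\begin{equation}\label{elem}
|\T|\gtrsim(\log\delta^{-1})^{-O(1)}\,\delta^{2\eta}\,R\,\delta^{-s}(R\delta^s)^{\frac{t-s}{e-1-s}},
\end{equation}
where the last exponent is $0$ if $s=t$. Under the hypotheses of (c), Ren \cite[Theorem 1.8]{Ren} proved that there is $\eps_1>0$ such that $|\T|\ge\delta^{-2s-\eps_1}$ whenever $\eta\le\eps_1$. This gives (c) if $R\le\delta^{-s-\eps_1/2}$, and \eqref{elem} gives it otherwise.

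\subsection{Information-theoretic methods}

We use pointwise information, which obeys the same rules as Kolmogorov complexity. All random variables take values in smooth manifolds, regarded as subsets of Euclidean spaces.

Fix a level $N\in\mathbb N$. For $r\in[0,1]$, let $x_r$ be the dyadic cube of side $2^{-\lfloor rN\rfloor}$ containing the variable $x$. A \emph{datum} is a finite list of such cubes. Within a datum, $x$ without a subscript means $x_1$. For discrete variables $v,w$ and a sample point $\omega$, put
\[
H_N(v\mid w)(\omega)=-\log\PP\big(v=v(\omega)\mid w=w(\omega)\big).
\]
The chain rule holds exactly. By Markov's inequality, each of the following holds outside an event of probability $2^{-\eps N}$:
\begin{gather}
H_N(v\mid w,w')\le H_N(v\mid w)+\eps N,\label{m1}\\
v\in S(w)\ \Longrightarrow\ H_N(v\mid w)\le\log|S(w)|+\eps N,\label{m2}\\
\omega\in G\ \Longrightarrow\ \PP(G\mid w)\ge2^{-\eps N}.\label{m3}
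\end{gather}
Here $S(w)$ is a prescribed finite set depending on $w$, and $G$ is a prescribed event. In \eqref{m1} the variable $w'$ need not be discrete. Finitely many variables give only polynomially many data at level $N$. So, by the Borel--Cantelli lemma, these statements almost surely hold for all large $N$ and all precisions at once.

A \emph{profile} at $\omega$ is the limit
\[
h(v\mid w)=\lim H_N(v\mid w)(\omega)/N
\]
along a non-principal ultrafilter. Every assertion about $h$ is made for almost every $\omega$ and for all ultrafilters simultaneously. Precisions may therefore be chosen depending on $h$. We write $I(v:v'\mid w)=h(v\mid w)-h(v\mid v',w)$, and we use the following rules without comment.

\begin{enumerate}
\item[(P1)] The chain rule holds, conditioning does not increase $h$, and $I$ is symmetric. Data formed from independent variables have $I=0$.

\item[(P2)] If $x$ ranges over an $e$-dimensional manifold, then $h(x_\rho\mid x_r)\le e(\rho-r)$ for $r\le\rho$. In particular $h$ is continuous in the precisions. If $z$ is a function of $x$ which is Lipschitz near $x(\omega)$, then $h(z_r\mid x_r)=0$, and we say that $x$ \emph{determines} $z$. We may thus work in any chart from a countable atlas.

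\item[(P3)] If the law of $x$ is $a$-Frostman, then $h(x_r)\ge ar$.

\item[(P4)] A variable $\xi$ in an $e$-dimensional manifold is \emph{generic over} $w$ if $h(\xi\mid w)=e$. Then $h(\xi_r\mid w)=er$ and $I(\xi:w)=0$, so $\xi$ may be added to the conditioning in any statement about $w$. By \eqref{m1} and the Lebesgue density theorem, $\xi$ is generic over $w$ if its law, given the variables in $w$, is absolutely continuous. We introduce such auxiliary variables freely. Generic matrices have full rank.

\item[(P5)] Let $x,y$ be independent, let $y$ have law $\nu$, and let $z=f(x,y)$ with $f$ almost surely locally Lipschitz. Put
\[
\ldim(z\mid x)=\liminf_{N\to\infty}-\tfrac1N\log\nu\{y':f(x,y')\in z_1\}.
\]
If $x$ and the variables in $w$ are jointly independent of $y$, then $h(z_r\mid w)\ge r\,\ldim(z\mid x)$ for every profile. Moreover, some profile has $h(z\mid x)=\ldim(z\mid x)$.
\end{enumerate}

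The inequality in (P5) follows from \eqref{m1}. For the equality, let $\tilde x$ be a fixed representative of the cube $x_1$. The cubes containing $z$ and $f(\tilde x,y)$ determine each other up to boundedly many choices, and the latter has the same law given $x_1$ as given $x$. Hence $H_N(z\mid x)=-\log\nu\{y':f(x,y')\in z_1\}+o(N)$.

By the mass distribution principle, if for a fixed $x$ we have $\ldim(z\mid x)\ge u$ for $\nu$-almost every $y$, then $f(x,\cdot)$ maps every set of positive $\nu$-measure to a set of Hausdorff dimension at least $u$.

\section{Complexity of subspaces}

We begin by restating Theorem \ref{thm:inc} in terms of profiles.

\begin{lemma}\label{lem:inc}
Let $\ell$ be a line through $x\in\R^e$ with direction $\theta$. Let $r_0<\rho$ and let $w$ be a datum containing $x_{r_0}$. Suppose that
\begin{equation}\label{inchyp}
\begin{aligned}
h(x_r\mid w)&\ge t(r-r_0)&&(r_0\le r\le\rho),\\
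h(\theta_r\mid x_\rho,w)&\ge sr&&(0\le r\le\rho-r_0).
\end{aligned}
\end{equation}
Then $I(x_\rho:\ell_\rho\mid w)\ge\gamma(\rho-r_0)$, with $\gamma$ as in Theorem \ref{thm:inc}(a) or (b).

The same holds in case (c) on any event $G$ for which there is a constant $C$ such that, at every level,
\begin{equation}\label{incbroad}
\PP\big(G\cap\{\angle(\theta,\Pi)\le\Delta\}\mid x_\rho,w\big)\le C\Delta^\kappa
\end{equation}
for all $d$-dimensional subspaces $\Pi$ and all $\Delta>0$.
\end{lemma}

\begin{proof}
In cases (a) and (b) it suffices to treat rational $s$ and $t$. Dilate $x_{r_0}$ to the unit cube. Then $x_\rho$ becomes a $\delta$-cube $Q$, where $\delta\sim2^{-(\rho-r_0)N}$, and $\ell$ falls in a $\delta$-tube $T$. Since $(\ell_\rho,w)$ leaves boundedly many choices for $T$, it is enough to bound the mutual information of $Q$ and $T$ given $w$.

Fix $\eps>0$ and a much smaller $\eta'>0$, and write $\approx$ for equality up to a factor $2^{O(\eta'N)}$. Let $S$ be the event that \eqref{inchyp} holds for $H_N/N$ with error $\eta'$, that $G$ occurs in case (c), that $H_N(Q,T\mid w)\le N^2$, and that
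\[
H_N(T\mid w)-H_N(T\mid Q,w)\le(\gamma-2\eps)\log\delta^{-1}.
\]
It suffices to show that $\PP(S)<2^{-\eta'N}$ for large $N$.

Suppose not. By pigeonholing, we may shrink $S$ and condition on one value of $w$ so that $\PP(S)\approx1$, and so that on $S$ the probabilities $\PP(Q)$, $\PP(T)$, $\PP(T\mid Q)$ are within a factor $2$ of constants $p_1,p_2,p_3$. Keep the cubes with $\PP(S\mid Q)\approx1$, and for each of them keep the tubes with $\PP(S\mid Q,T)\approx1$. This leaves $\approx1/p_1$ cubes, each with $\approx1/p_3$ tubes, and at most $2/p_2$ tubes in all.

The weights are essentially uniform, so \eqref{inchyp} and \eqref{incbroad} give the non-concentration conditions of a configuration, with constants $2^{O(\eta'N)}$. These persist when we pass to families of tubes of a common size $R\approx1/p_3$. Theorem \ref{thm:inc} gives $p_3/p_2\ge2^{-O(\eta'N)}\delta^{-\gamma+\eps}$, which contradicts the definition of $S$.
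\end{proof}

The next lemma is Kaufman's argument \cite{Kau}, applied to bilinear forms.

\begin{lemma}\label{lem:kau}
Let $M$ be a matrix and let the pair of vectors $(\xi,\zeta)$ be generic over $(M,w)$. Then $z=\xi^TM\zeta$ satisfies
\[
h(z_\rho\mid\xi,\zeta,w)\ge\min_{0\le r\le\rho}\{h(M_r\mid w)+\rho-r\}.
\]
\end{lemma}

\begin{proof}
Write $\tau=(\xi,\zeta)\in\R^e$ and $\delta=2^{-\rho N}$. Fix rationals $b$, $C$ and $\eps>0$. Let $G_0$ be the event that $H_N(M_r\mid w)\ge(b-\rho+r)N$ for all $r\le\rho$. Let $G\subseteq G_0$ be the event that moreover $|M|,|\tau|\le C$ and
\[
H_N(\tau\mid M,w)\ge(e-\eps)N,\qquad H_N(\tau\mid w)\le(e+\eps)N.
\]
Condition on a value of $w$. Let $\lambda$ be the law of the centre of $M_1$, restricted to $G_0$. It gives mass $\lesssim2^{-(b-\rho+r)N}$ to balls of radius $2^{-rN}$, for $r\le\rho$. On $G$, the joint law of $(M_1,\tau_1)$ is at most $2^{\eps N}$ times the product of $\lambda$ and Lebesgue measure. Hence, for $\omega\in G$,
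\[
\phi(\omega):=\PP\big(G\cap\{z_\rho=z_\rho(\omega)\}\mid\tau_1=\tau_1(\omega)\big)
\le2^{2\eps N}\lambda\{M':|\xi^T(M-M')\zeta|\lesssim\delta\}.
\]

For a fixed matrix $A$, we have $|A\zeta|\ge\|A\|\,|\zeta\cdot v|$ for some unit vector $v$. Integrating first in $\xi$ shows that $\{|\tau|\lesssim1:|\xi^TA\zeta|\lesssim\delta\}$ has Lebesgue measure $\lesssim N\min\{1,\delta/\|A\|\}$. Summing over dyadic values of $\|M-M'\|$ gives
\[
\mathbb E[1_G\phi]\lesssim N^22^{(3\eps-b)N}.
\]
By Markov's inequality and \eqref{m3}, outside events of summable probability we have $H_N(z_\rho\mid\tau,w)\ge(b-6\eps)N$ on $G$. Now let $b$ increase to the minimum in the statement, and let $\eps\to0$.
\end{proof}

\begin{theorem}\label{thm:block}
Let $M$ be a $k\times q$ matrix, and let the pair of square matrices $(U,V)$ be generic over $(M,w)$. Let $B$ be the upper left $k'\times q'$ block of $UMV$, where $k',q'\ge1$. Put
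\[
b=k'q',\qquad\beta=(k'-1)(q-q')+(q'-1)(k-k').
\]
Let $r_0\le\rho$ and write $g(\,\cdot\,)=h(\,\cdot\mid M_{r_0},U,V,w)$. Then
\[
g(B_\rho)\ge\min_{r_0\le r\le\rho}\{g(M_r)-\beta(r-r_0)+b(\rho-r)\}.
\]
\end{theorem}

\begin{proof}
Let $r^*$ be the least $r\in[r_0,\rho]$ with $g(B_\rho\mid B_r)=b(\rho-r)$. It suffices to prove that
\begin{equation}\label{blockgoal}
g(M_{r^*})\le g(B_{r^*})+\beta(r^*-r_0).
\end{equation}
We may assume that $r^*>r_0$. By minimality,
\begin{equation}\label{deficit}
g(B_{r^*}\mid B_r)<b(r^*-r)\qquad(r_0\le r<r^*).
\end{equation}

Let $z=\xi^TM\zeta$ be an entry of $B$, where $\xi^T$ is a row of $U$ and $\zeta$ is a column of $V$. Let $C^z$ list the other $k'-1$ of the first $k'$ rows of $UM$, and the other $q'-1$ of the first $q'$ columns of $MV$. Given $U$ and $V$, the list $C^z$ is equivalent to the entries of $B$ other than $z$, together with exactly $\beta$ further entries of $UMV$.

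The list $C^z$ does not involve $\xi$ or $\zeta$. We may therefore apply Lemma \ref{lem:kau} after adding to $w$ the cubes $M_{r_0}$ and $C^z_{r^*}$, the other rows of $U$, and the other columns of $V$. This gives $r_z\in[r_0,r^*]$ such that
\begin{equation}\label{entry}
g(z_{r^*}\mid C^z_{r^*})\ge g(M_{r_z}\mid C^z_{r^*})+r^*-r_z.
\end{equation}

Suppose that $r_z<r^*$ for every entry $z$, and put $r=\max_zr_z$. Since $M_{r_z}$ determines $z_{r_z}$, inequality \eqref{entry} gives $g(z_{r^*}\mid z_{r_z},C^z_{r^*})\ge r^*-r_z$. By (P2) it follows that $g(z_{r^*}\mid z_r,C^z_{r^*})=r^*-r$. As $C^z$ determines all the other entries of $B$, the chain rule gives $g(B_{r^*}\mid B_r)\ge b(r^*-r)$. This contradicts \eqref{deficit}.

So $r_z=r^*$ for some $z$. Then \eqref{entry} gives
\[
g(M_{r^*})=g(M_{r^*},C^z_{r^*})\le g(z_{r^*},C^z_{r^*})\le g(B_{r^*})+\beta(r^*-r_0),
\]
which is \eqref{blockgoal}.
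\end{proof}

If $k'=k$, then $U$ plays no role and will be omitted. The same applies to $V$ if $q'=q$. When $M$ is a vector we have $\beta=0$, and the next corollary is a form of the classical projection and slicing theorems.

\begin{corollary}\label{cor:block}
In the setting of Theorem \ref{thm:block} the following hold.
\begin{enumerate}
\item[(i)] If $g(M_r)\ge\alpha(r-r_0)$ on $[r_0,\rho]$, then $g(B_r)\ge\min\{\alpha-\beta,b\}(r-r_0)$ on $[r_0,\rho]$.
\item[(ii)] If $h(M_r\mid w)\ge\alpha r$ on $[0,1]$ and $\alpha\ge\beta+b$, then $B$ is generic over $(U,V,w)$, and $h(M_r\mid B,U,V,w)\ge(\alpha-b)r$ on $[0,1]$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) is immediate, and it gives the genericity in (ii). Suppressing $U,V,w$, Theorem \ref{thm:block} on the interval $[r,1]$ gives
\begin{align*}
h(M_r\mid B)&=h(M_r)+h(B\mid M_r)-b\\
&\ge\min_{r'\ge r}\{h(M_{r'})-\beta(r'-r)-br'\}\ge(\alpha-b)r.\qedhere
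\end{align*}
\end{proof}

The following property is our substitute for a Frostman condition on slices.

\begin{definition}\label{def:pencil}
Let $E'\subset E$ be random linear subspaces with $\dim E/E'=1$. This flag has \emph{pencil dimension at least $\alpha$} if there is a constant $c>0$ with the following property. For every profile and every $\rho\in(0,1]$ there is $r_0\le(1-c)\rho$ such that
\[
h(E_r\mid E_{r_0},E'_\rho)\ge\alpha(r-r_0)\qquad(r_0\le r\le\rho).
\]
\end{definition}

\begin{proposition}\label{prop:pencil}
Let $1\le l\le k$, $1\le m\le q$ and $0<s'<s\le1$, and put $d=l+m-1$. Let $K\in G(k+q,q)$ have a Frostman law of exponent $(q-m)k+m(l-1)+s$. Let $E'\subset E$ be a uniformly random flag in $K$, of dimensions $q-m$ and $q-m+1$. Then this flag has pencil dimension at least $d-1+s'$.
\end{proposition}

\begin{proof}
Fix $\rho$. We have $h(E'_\rho\mid K_\rho)\ge m(q-m)\rho$ and $h(E'_\rho)\le(q-m)(k+m)\rho$. By the chain rule,
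\[
h(K_\rho\mid E'_\rho)\ge(m(l-1)+s)\rho.
\]
Put $\alpha=m(l-1)+s'$, and let $r_0$ minimize $h(K_r\mid E'_\rho)-\alpha r$ on $[0,\rho]$. This function is at most $0$ at $r_0$, is at least $(s-s')\rho$ at $\rho$, and grows at rate at most $mk$. Hence $r_0\le(1-c)\rho$ with $c=(s-s')/(mk)$, and
\[
h(K_r\mid K_{r_0},E'_\rho)\ge\alpha(r-r_0)\qquad(r_0\le r\le\rho).
\]

Identify $\R^{k+q}/E'$ with $\R^k\times\R^m$, smoothly in $E'$, so that $K/E'$ is the graph of a $k\times m$ matrix $M$. The line $E/E'$ is spanned by $(Mv,v)$, where the direction $[v]$ has an absolutely continuous law given $(K,E')$. Choosing the length of $v$ at random, we may take $v$ to be the first column of a matrix $V$ which is generic over $(K,E')$. Let $U$ be generic over all these variables.

Apply Corollary \ref{cor:block}(i) to the $l\times1$ block, for which $\beta=(l-1)(m-1)$. It gives
\[
h\big((Mv)_r\mid K_{r_0},E'_\rho,U,V\big)\ge(l-1+s')(r-r_0).
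\]
Given $E'_\rho$, the cube $E_r$ determines $[v]_r$, and it determines $(Mv)_r$ once $V$ is known. Therefore
\begin{align*}
h(E_r\mid E_{r_0},E'_\rho)&\ge h(E_r\mid K_{r_0},[v]_{r_0},E'_\rho)\\
&\ge(m-1)(r-r_0)+(l-1+s')(r-r_0).\qedhere
\end{align*}
\end{proof}

We now lift the planar incidence estimate to higher dimensions. For the rest of this section, $d\ge1$ is an integer, $s\in(0,1]$, $t\in(0,2]$, and $y\in\R^n$ satisfies
\begin{equation}\label{yhyp}
h(y_r)\ge(d-1+t)r\qquad(0\le r\le1).
\end{equation}

\begin{lemma}\label{lem:matrix}
Let $n\ge d+1$, and let $A$ be a $d\times n$ matrix with $h(A_r\mid y)\ge(dn-1+s)r$ on $[0,1]$. Then $I(y:A,Ay)\ge d-1+\Psi(s,t)$.
\end{lemma}

\begin{proof}
Let $(U,V)$ be generic over $(y,A)$. Let $\theta$ be the lower right entry of $UAV$, let $\Gamma$ list the other entries, and put $w_0=(\Gamma,U,V)$.

Apply Corollary \ref{cor:block}(ii) to the first $n-1$ columns of $AV$, for which $\beta+b=dn-1$. These columns are generic over $(y,V)$. Given them and $(y,V)$, the last column has complexity at least $(d-1+s)r$ at precision $r$. If $d>1$, apply the same corollary to the last column and the first $d-1$ rows of $U$. We conclude that
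\begin{equation}\label{theta}
w_0\text{ is generic over }y,\qquad h(\theta_r\mid y,w_0)\ge sr.
\end{equation}

Form a $(d+1)\times n$ matrix $\Gamma^*$ from $UAV$ by replacing $\theta$ with $0$ and appending the row $(0,\dots,0,1)$. It has full rank, because $\Gamma$ is generic. Put $z=\Gamma^*V^{-1}y=(z',P)\in\R^{d-1}\times\R^2$. Then
\[
UAy=\big(z',\ (1,\theta)\cdot P\big).
\]
We claim that
\begin{equation}\label{slice}
h(z'\mid w_0)=d-1,\qquad h(P_r\mid z',w_0)\ge tr.
\end{equation}

To see this, complete $\Gamma^*$ to an invertible matrix $\tilde\Gamma$ by appending coordinate vectors. Take a new generic $(d+1)\times(d+1)$ matrix $F$, and define $\Lambda$ by $\tilde\Gamma V^{-1}=\operatorname{diag}(F,\mathrm{Id})\Lambda$. Given $\Gamma$, the pairs $(F,V)$ and $(F,\Lambda)$ determine each other, so $(F,\Lambda)$ is generic over $(y,\Gamma,U)$. We have $z=Fz''$, where $z''$ consists of the first $d+1$ coordinates of $\Lambda y$. By \eqref{yhyp} and Corollary \ref{cor:block}(i),
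\[
h(z''_r\mid\Lambda,\Gamma,U)\ge(d-1+t)r.
\]
This is \eqref{slice} if $d=1$. Otherwise \eqref{slice} follows from Corollary \ref{cor:block}(ii), applied to $z''$ and $F$.

Let $\ell\subset\R^2$ be the line through $P$ with normal $(1,\theta)$. By \eqref{theta} and \eqref{slice}, case (a) of Lemma \ref{lem:inc} applies on $[0,1]$ and gives $I(P:\ell\mid z',w_0)\ge\Psi(s,t)$. Finally, $(A,Ay,U,V)$ determines $(w_0,z',\ell)$, so
\begin{align*}
I(y:A,Ay)&=I(y:A,Ay,U,V)\ge I(y:z',\ell\mid w_0)\\
&\ge h(z'\mid w_0)+I(P:\ell\mid z',w_0)\ge d-1+\Psi(s,t).\qedhere
\end{align*}
\end{proof}

\begin{theorem}\label{thm:flat}
Let $\Theta$ be a random non-zero proper subspace of $\R^n$ of fixed dimension. Let $\Theta'$ be a hyperplane of $\Theta$ whose law given $(y,\Theta)$ is absolutely continuous. Suppose that for every $\rho\in(0,1]$ there is $r<\rho$ with
\begin{equation}\label{flathyp}
h(\Theta_\rho\mid\Theta_r,\Theta'_\rho,y)\ge(d-1+s)(\rho-r).
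\end{equation}
Then the affine subspace $J=y+\Theta$ satisfies $I(y:J)\ge d-1+\Psi(s,t)$.
\end{theorem}

\begin{proof}
In this proof, put $q=\dim\Theta$ and $k=n-q$. Given $\Theta'$, the subspace $\Theta$ ranges over a $k$-dimensional manifold, so \eqref{flathyp} forces $d\le k$. Choose a chart in which $\Theta=\{(Mv,v):v\in\R^q\}$ for a $k\times q$ matrix $M$. Then $\Theta'$ corresponds to a hyperplane $Q\subset\R^q$. We may take $Q$ to be the span of the first $q-1$ columns of a matrix $V$ which is generic over $(y,M)$.

Let $U$ be a $k\times k$ matrix which is generic over $(y,M,V)$. Let $\bar U$ consist of its first $d$ rows, and put $B=\bar UM$. Write $g(\,\cdot\,)=h(\,\cdot\mid y,U,V)$. We claim that
\begin{equation}\label{Bbig}
g(B_r)\ge(dq-1+s)r\qquad(0\le r\le1).
\end{equation}

Suppose not. Then for some $s'\in(0,s)$ the function $g(B_r)-(dq-1+s')r$ attains a negative minimum, say at $\rho>0$. Thus
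\begin{equation}\label{Bsmall}
g(B_\rho\mid B_r)\le(dq-1+s')(\rho-r)\qquad(r\le\rho).
\end{equation}
Let $B'$ consist of the first $q-1$ columns of $BV$, and let $r_0\le\rho$ be arbitrary. Theorem \ref{thm:block}, applied to $B$, gives $r\in[r_0,\rho]$ such that
\[
g(B'_\rho\mid B_{r_0})\ge g(B_r\mid B_{r_0})-(d-1)(r-r_0)+d(q-1)(\rho-r).
\]
(If $q=1$, take $r=r_0$.) Subtracting this from $g(B_\rho\mid B_{r_0})$ and using \eqref{Bsmall}, we get
\begin{equation}\label{upper}
g(B_\rho\mid B_{r_0},B'_\rho)\le(d-1+s')(\rho-r_0)\qquad\text{for every }r_0\le\rho.
\end{equation}

On the other hand, take $r$ from \eqref{flathyp}. Let $r_0$ be the least minimizer of $h(\Theta_{r'}\mid\Theta'_\rho,y)-(d-1+s)r'$ over $r'\in[r,\rho]$. Then $r_0<\rho$, and
\[
h(\Theta_{r'}\mid\Theta_{r_0},\Theta'_\rho,y)\ge(d-1+s)(r'-r_0)\qquad(r_0\le r'\le\rho).
\]
We may add $V$ to the conditioning here. Indeed, $h(V\mid\Theta_{r'},\Theta'_\rho,y)$ lies between $h(V\mid\Theta,Q_\rho,y)$ and $h(V\mid Q_\rho)$. Both of these equal $q^2-(q-1)\rho$, so it does not depend on $r'$.

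Write $MV=(M',z)$, where $z$ is the last column. Given $V$, the subspace $\Theta'$ is equivalent to $M'$, and $\Theta$ is equivalent to $(M',z)$. So Corollary \ref{cor:block}(i), applied to the vector $z$, gives
\[
g\big((\bar Uz)_\rho\mid z_{r_0},M'_\rho\big)\ge(d-1+s)(\rho-r_0).
\]
The left side is at most $g(B_\rho\mid B_{r_0},B'_\rho)$. This contradicts \eqref{upper} and proves \eqref{Bbig}.

The $d\times n$ matrix $A=(\bar U,-B)$ annihilates $\Theta$. By \eqref{Bbig},
\[
h(A_r\mid y)\ge dkr+g(B_r)\ge(dn-1+s)r.
\]
Since $(J,U)$ determines $(A,Ay)$, Lemma \ref{lem:matrix} gives
\[
I(y:J)=I(y:J,U)\ge I(y:A,Ay)\ge d-1+\Psi(s,t).\qedhere
\]
\end{proof}

\section{Proof of the main theorems}

For $a$ and $u$ as in \eqref{range} we have $1\le l\le k$ and $1\le m\le q$. Put
\[
d=l+m-1,\qquad u'=u-l+1\in(0,1],\qquad t=a-d+1\in[u',u'+1).
\]
Then $\sigma=\max\{0,2u'-t\}\le1$, and
\begin{equation}\label{num}
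l-1+\Psi(s,t)\ge u\qquad\text{whenever }\sigma\le s\le1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:ort}]
Assume first that $Y$ carries an $a$-Frostman measure $\nu$. We describe $V$ by $K=V^\perp\in G(n,q)$. The exceptional set is contained in the Borel set of those $K$ for which $\ldim(p_Vy\mid K)<u$ on a set of $y$ of positive $\nu$-measure.

The right side of \eqref{ort} equals $(q-m)k+m(l-1)+\sigma$. If the Borel set has larger dimension, then it carries a Frostman measure $\mu$ of exponent $(q-m)k+m(l-1)+s$, for some $s\in(0,1]$ with $s\ge\sigma$.

Let $K$ and $y$ be independent, with laws $\mu$ and $\nu$. Choose $E'\subset E\subseteq K$ as in Proposition \ref{prop:pencil}. The flag is independent of $y$, so Theorem \ref{thm:flat} applies to $\Theta=E$ with any $s'<s$. Letting $s'\uparrow s$, we get
\[
d-1+\Psi(s,t)\le I(y:y+E)\le h(y+E\mid K,E)\le h(p_Vy\mid K)+m-1
\]
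for every profile. By (P5) and \eqref{num}, $\ldim(p_Vy\mid K)\ge u$ almost surely. This is a contradiction.

For a general analytic set, apply this with $(a-\eps,u-\eps)$ in place of $(a,u)$. For small $\eps$ this leaves $l$ and $m$ unchanged and does not increase $\sigma$. Then take a countable union.
\end{proof}

For radial projections we use homogeneous coordinates. Put $\hat y=(y,1)\in\R^{n+1}$. For a linear subspace $E\subset\R^{n+1}$, let $\pi_Ey$ be the line spanned by $p_{E^\perp}\hat y$. For a linear subspace $\Pi$, let $\Pi(\Delta)$ be the set of $y$ for which $\hat y/|\hat y|$ lies within $\Delta$ of $\Pi$. The distance between two subspaces of equal dimension is the norm of the difference of their orthogonal projections.

In the next two results, $d\ge1$, $s\in(0,1]$ and $t\in(0,2]$ are arbitrary. We consider a random subspace $E\subset\R^{n+1}$, a uniformly random hyperplane $E'$ of $E$, and a point $y$ independent of both, subject to the following conditions.
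\begin{itemize}
\item[(C1)] The law $\nu$ of $y$ is $(d-1+t)$-Frostman.
\item[(C2)] The flag $E'\subset E$ has pencil dimension at least $d-1+s$.
\item[(C3)] Almost surely, $\nu(\Pi(0))=0$ for all $\Pi\supseteq E$ with $\dim\Pi/E\le d$.
\end{itemize}
Let $\G(E')$ be the set of $\Pi\supset E'$ with $\dim\Pi/E'=d+1$, and let $\G(E)$ be the set of those which contain $E$. We first make (C3) quantitative.

\begin{lemma}\label{lem:broad}
Assume (C1)--(C3), and that $\ldim(\pi_Ey\mid E)\ge d-1$ almost surely. Then there is $\kappa_0>0$, and there are events $G$ of probability arbitrarily close to $1$, such that
\[
\PP\big(G\cap\{y\in\Pi(\Delta)\}\mid E,E'\big)\le C_G\Delta^{\kappa_0}
\]
for all $\Pi\in\G(E)$ and $\Delta>0$. Here we condition on the exact flag.
\end{lemma}

\begin{proof}
\emph{Step 1: smaller subspaces carry little mass.}
Put $z=p_E\hat y/|p_{E^\perp}\hat y|$, written in orthonormal coordinates on $E$. Let $\xi$ be a normal to $E'$ in $E$ of random length, so that $\xi$ is generic over $(E,y)$. The triple $(E,\pi_Ey,z)$ determines $y$. Given $(E,\xi)$, the point $\pi_{E'}y$ is equivalent to $(\pi_Ey,\xi\cdot z)$.

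Let $b=h(\pi_Ey\mid E)\ge d-1$. By Lemma \ref{lem:kau}, (P2) and (C1),
\begin{align*}
h(\pi_{E'}y\mid E')&\ge b+\min_r\{h(z_r\mid\pi_Ey,E)+1-r\}\\
&\ge b+\frac{h(z\mid\pi_Ey,E)}n\ge b+\frac{d-1+t-b}n\ge d-1+\frac tn.
\end{align*}
Put $\eps_1=t/(2n)$. Let $G_0$ be the event that $y\notin E'(1/N_0)$ and that, for all $N\ge N_0$, the level $N$ cube containing $\pi_{E'}y$ has $\pi_{E'}\nu$-measure at most $2^{-(d-1+\eps_1)N}$. By (P5), $\PP(G_0)\to1$ as $N_0\to\infty$.

For a given flag, let $\nu_0$ be the restriction of $\nu$ to the section of $G_0$. Covering a $(d-1)$-dimensional projective subspace by cubes gives
\begin{equation}\label{small}
\nu_0(\Sigma(\Delta))\lesssim_{N_0}\Delta^{\eps_1}\qquad\text{if }\Sigma\supset E'\text{ and }\dim\Sigma/E'=d.
\end{equation}
We will combine this with the following fact.

\begin{itemize}
\item[($*$)] If $\Pi_1,\Pi_2\in\G(E')$ are at distance at least $\alpha$, then there is $\Sigma$ as in \eqref{small} such that every vector within $\Delta$ of both $\Pi_1$ and $\Pi_2$ is within $3\Delta/\alpha$ of $\Sigma$.
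\end{itemize}
Indeed, there is a unit vector $v\perp\Pi_2$ with $|p_{\Pi_1}v|\ge\alpha$, and we can take $\Sigma=\Pi_1\cap v^\perp$.

\emph{Step 2: there is one heavy plate at each scale.}
Let $c$ be the constant in Definition \ref{def:pencil}. Choose an integer $p>4$ so large that $\eta=2/p$ and $\kappa=\eta\eps_1/2$ satisfy $2\kappa+2\eta n<sc$. Put $\delta=2^{-N}$.

Fix a representative $\tilde E'$ of the cube $E'_1$. For a large constant $C$, choose subspaces $\tilde\Pi_i\in\G(\tilde E')$ successively, for as long as $\tilde\Pi_i(C\delta)$ can be made to have $\nu$-measure more than $\delta^\kappa$ outside the sets already chosen. At most $\delta^{-\kappa}$ subspaces are chosen, and the list depends only on the cube $E'_1$. Rotate each $\tilde\Pi_i$ through an angle $O(\delta)$ to obtain $\Pi_i\in\G(E')$. Then
\[
\nu\Big(\Pi(\delta)\setminus\bigcup_i\Pi_i(C'\delta)\Big)\le\delta^\kappa\qquad\text{for all }\Pi\in\G(E').
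\]
Call $\Pi_i$ \emph{near} if it is within $\delta^{1-\eta}$ of a member of $\G(E)$. Let $\Pi\in\G(E)$. By ($*$) and \eqref{small}, the $\Pi_i$ which are not near contribute in total $\lesssim\delta^{-\kappa}\delta^{\eta\eps_1}=\delta^\kappa$ to $\nu_0(\Pi(\delta))$.

We claim that almost surely, for all large $N$, any two near subspaces are within $\delta^\eta$ of each other. Suppose that this fails at level $N$, and apply ($*$) to the corresponding pair $\tilde\Pi_i,\tilde\Pi_j$. It shows that a unit vector in $E\cap E'^\perp$ lies within $O(\delta^{1-2\eta})$ of one of at most $\delta^{-2\kappa}$ linear subspaces of dimension $d$. These subspaces depend only on $E'_1$. If the failure occurs for infinitely many $N$, then by \eqref{m2} a profile along those levels satisfies
\[
h(E\mid E_{r_0},E')\le(d-1)(1-r_0)+2\kappa+2\eta n\qquad\text{for every }r_0.
\]
This contradicts (C2) with $\rho=1$, and proves the claim.

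Consequently, for all large $N$ there is $\Pi^N\in\G(E)$ such that the plate $T_N=\Pi^N(2^{-N/p})$ contains $\Pi_i(C'\delta)$ for every near $\Pi_i$. We can choose $\Pi^N$ as a Borel function of the flag. Thus
\begin{equation}\label{oneplate}
\nu_0\big(\Pi(2^{-N})\setminus T_N\big)\lesssim2^{-\kappa N}\qquad\text{for all }\Pi\in\G(E).
\end{equation}

\emph{Step 3: removing the heavy plates.}
Put $N_{i+1}=pN_i$, starting from a large $N_1$. The plate $T_{N_{i+1}}$ has width $2^{-N_i}$, so \eqref{oneplate} applies to it at level $N_i$. Hence
\[
\nu_0\Big(\bigcup_iT_{N_i}\Big)\le\nu(T_{N_1})+O\Big(\sum_i2^{-\kappa N_i}\Big).
\]
By (C3) and the compactness of $\G(E)$, the right side tends to $0$ as $N_1\to\infty$.

Let $G$ be the part of $G_0$ on which \eqref{oneplate} holds for all $N\ge N_1$ and $y\notin\bigcup_iT_{N_i}$. Its probability is close to $1$ if $N_0$ and then $N_1$ are large. For $2^{-N_{i+1}}<\Delta\le2^{-N_i}$, inequality \eqref{oneplate} bounds the probability in the statement by $O(2^{-\kappa N_i})=O(\Delta^{\kappa/p})$. So we can take $\kappa_0=\kappa/p$.
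\end{proof}

\begin{proposition}\label{prop:boot}
Under (C1)--(C3), almost surely
\[
\ldim(\pi_Ey\mid E)\ge d-1+\Psi(s,t).
\]
\end{proposition}

\begin{proof}
We use induction on $d$. Write $\ldim(\pi_Ey\mid E)=d-1+\tau$. Then $\tau\ge0$ almost surely. This is trivial if $d=1$. If $d>1$, it follows from the inductive hypothesis, since (C1)--(C3) hold with $(d-1,1,1)$ in place of $(d,s,t)$.

Let $\Theta$ and $\Theta'$ be the images of $E$ and $E'$ under the map $(z,\lambda)\mapsto z-\lambda y$ from $\R^{n+1}$ to $\R^n$. Since $\hat y\notin E$ almost surely, this map is injective on $E$. So $\Theta'$ is a hyperplane of $\Theta$ with an absolutely continuous law given $(y,\Theta)$. The affine subspace $J=y+\Theta$ corresponds to $E+\R\hat y$, and therefore
\begin{equation}\label{IJ}
I(y:J)\le h(J\mid E)=h(\pi_Ey\mid E).
\end{equation}

We verify \eqref{flathyp}. The projective space of $\R^{n+1}/E'$ has dimension $e=n-\dim E'$, and $e\ge d+1$ by (C3). Take an affine chart $\R^e$ of it, depending smoothly on $E'$, which contains $x=E/E'$ and the image of $y$. Let $\ell$ be the line through these two points, and let $\theta$ be its direction. Given the flag, $\theta$ is equivalent to $\pi_Ey$.

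Given $\rho$, take $r_0$ from (C2) and put $w=(E_{r_0},x_{r_0},E'_\rho)$. By (C2) and (P5),
\[
h(x_r\mid w)\ge(d-1+s)(r-r_0)\ \text{ on }[r_0,\rho],\qquad
h(\theta_r\mid x_\rho,w)\ge(d-1+\tau)r.
\]
So Lemma \ref{lem:inc} gives
\[
I(x_\rho:\ell_\rho\mid w)\ge(d-1+s_*)(\rho-r_0)
\]
in each of the following two cases.

First, by case (b), it holds with $s_*=\min\{s,\tau\}$.

Second, by case (c), it holds with $s_*=\eps_0>0$. To check \eqref{incbroad}, intersect an event from Lemma \ref{lem:broad} with the event that $x$ and the image of $y$ lie in a fixed compact part of a fixed chart. If $\theta$ makes an angle at most $\Delta$ with a $d$-dimensional subspace $\Pi_0\subset\R^e$, then $y\in\Pi(O(\Delta))$, where $\Pi\in\G(E)$ corresponds to $x+\Pi_0$. As $(x_\rho,w)$ is a function of the flag, \eqref{incbroad} follows. Countably many such events cover almost every sample point.

Now $y$ is independent of $(x,w)$. Also $(y,w)$ determines $\Theta_{r_0}$ and $\Theta'_\rho$, and $(\Theta_\rho,y,w)$ determines $\ell_\rho$. Hence
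\[
I(x_\rho:\ell_\rho\mid w)\le I(x_\rho:\ell_\rho\mid y,w)\le h(\ell_\rho\mid y,w)\le h(\Theta_\rho\mid\Theta_{r_0},\Theta'_\rho,y).
\]
Thus \eqref{flathyp} holds with $s_*$ in place of $s$. Apply Theorem \ref{thm:flat} and \eqref{IJ} to a profile with $h(\pi_Ey\mid E)=d-1+\tau$. We obtain $\tau\ge\Psi(s_*,t)$, provided that $s_*>0$.

The second case shows that $\tau>0$. The first case then gives
\[
\tau\ge\Psi(\min\{s,\tau\},t).
\]
If $\tau\ge s$ we are done. Otherwise $\tau\ge\min\{(\tau+t)/2,t,1\}$, which implies $\tau\ge\min\{t,1\}\ge\Psi(s,t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Define $d$ and $t$ as at the start of this section. Replace $\nu$ by its normalized restriction to $W$. It then vanishes on all proper affine subspaces of $W$.

Let $K$ and $\hat W$ be the linear spans of $L\times\{1\}$ and $W\times\{1\}$. The map $L\mapsto K$ is a diffeomorphism of $\A$ onto an open subset of $G(n+1,q)$, and $\pi_L$ agrees with $\pi_K$ up to a projective change of coordinates. The condition $u\le\dim_H(\pi_LW)$ says that
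\begin{equation}\label{nondeg}
\dim(K+\hat W)/K\ge l+1.
\end{equation}

Consider the Borel set of those $K$ which satisfy \eqref{nondeg} and have $\ldim(\pi_Ky\mid K)<u$ on a set of positive $\nu$-measure. It contains the set in \eqref{main}. If \eqref{main} fails, then it carries a Frostman measure $\mu$ of exponent
\[
(q-m)(k+1)+m(l-1)+s,\qquad\text{where }s\in(0,1],\ s\ge\sigma.
\]
Let $K$ and $y$ be independent, with laws $\mu$ and $\nu$. Choose $E'\subset E\subseteq K$ by Proposition \ref{prop:pencil}, with $k+1$ in place of $k$. Then (C1) holds, and (C2) holds with any $s'<s$.

Since $E$ is a uniformly random subspace of codimension $m-1$ in $K$, almost surely
\[
\dim(E+\hat W)/E=\min\{\dim\hat W,\ \dim(K+\hat W)/K+m-1\}\ge d+1.
\]
Here we used \eqref{nondeg} and $\dim W\ge a>d-1$. So no subspace $\Pi$ as in (C3) contains $\hat W$, and (C3) follows. Also $\hat y\notin K$ almost surely, by \eqref{nondeg}.

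Given $K$, $E$ and $\pi_Ky$, the point $\pi_Ey$ ranges over a manifold of dimension $m-1$. By Proposition \ref{prop:boot} and (P5), letting $s'\uparrow s$, every profile satisfies
\[
d-1+\Psi(s,t)\le h(\pi_Ey\mid K,E)\le h(\pi_Ky\mid K)+m-1.
\]
By \eqref{num}, $\ldim(\pi_Ky\mid K)\ge u$ almost surely. This contradiction proves \eqref{main}.

\emph{Sharpness.}
It is shown in \cite{CCLLMS} that, for all admissible parameters, the supremum over analytic sets of the left side of \eqref{ort} is at least the right side. Apply this to projections from $\R^{m+l}$ onto $l$-planes, with a dimension slightly larger than $a$, and pass to a compact subset. For any $\eps>0$ we obtain a compact set $A\subset\R^{m+l}$ carrying an $a$-Frostman measure, and a set $\mathcal E\subseteq G(m+l,m)$, such that
\[
\dim_H\mathcal E\ge m(l-1)+\sigma-\eps,\qquad \dim_H(p_{K_0^\perp}A)<u\quad(K_0\in\mathcal E).
\]

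Regard $\R^{m+l}$ as a subspace of $\R^n\subset\R^{n+1}$. Let $Z$ be a Cantor set of box dimension zero on the moment curve in $\R^n$, with a non-atomic probability measure. Put $Y=A+Z$, and let $\nu$ be the convolution of the two measures. It is $a$-Frostman and vanishes on hyperplanes, so $W=\R^n$.

Suppose that $K\in G(n+1,q)$ and $K\cap\R^{m+l}=K_0\in\mathcal E$. Then $\pi_K$ is a locally Lipschitz function of $p_{K_0^\perp}$, so
\[
\dim_H(\pi_KY)\le\dim_H(p_{K_0^\perp}A+p_{K_0^\perp}Z)<u.
\]
For each $K_0$, the quotient $K/K_0$ ranges over an open subset of $G(n+1-m,q-m)$. So these $K$ form a set of dimension at least $(q-m)(k+1)+\dim_H\mathcal E$, which is within $\eps$ of the right side of \eqref{main}.

It remains to make sure that these centres do not lie at infinity. Take $n+1$ linearly independent hyperplanes of $\R^{n+1}$ close to $\R^n\times\{0\}$, so that they miss $Y\times\{1\}$. No $K$ lies in all of them. So for one of them, the subspaces $K$ not contained in it still form a set of the same dimension. A projective transformation sending that hyperplane to infinity completes the construction.
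\end{proof}

\section{Concluding remarks}

\begin{remark}
The condition on $\pi_LW$ in Theorem \ref{thm:main} cannot be dropped. Suppose that $a\le m+l-1$ and that $Y$ lies in a plane $W$ of dimension $m+l-1$. Every centre with $\dim(K\cap\hat W)\ge m$ has $\dim_H(\pi_LY)\le l-1<u$. These centres form a set of dimension $q(k+1)-m(k-l+1)$, which exceeds the right side of \eqref{main} by $m-\sigma$.
\end{remark}

\begin{remark}
The only deep input to Theorem \ref{thm:ort} is the planar theorem of Ren and Wang. Theorem \ref{thm:main} also uses Ren's $\eps$-improvement, and only to show that $\tau>0$ in Proposition \ref{prop:boot}. Our arguments concern dimension alone, and do not decide when the projections have positive measure.
\end{remark}

\end{document}
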